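\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem*{prop}{Proposition}

\newcommand{\ve}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fb}{\mathfrak b}
\newcommand{\leg}[2]{\bigl(\tfrac{#1}{#2}\bigr)}
\numberwithin{equation}{section}

\begin{document}

\title{The Bombieri--Vinogradov theorem for binary quadratic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf 1.} The Generalized Riemann Hypothesis (GRH) implies that every reduced residue class to a large modulus $q$ contains a prime below $q^{2+\ve}$. On average no hypothesis is needed: by the theorem of Bombieri \cite{Bom} and Vinogradov \cite{Vin} from 1965, this holds for almost all $q$. If we are content with almost all residue classes, the theorem of Barban, Davenport and Halberstam lowers the exponent to $1+\ve$. Both results rest on the large sieve.

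The same questions can be asked about the primes represented by positive definite binary quadratic forms. The discriminant $\Delta$ then replaces the modulus, and the classes of forms replace the residue classes. Under GRH every primitive form represents a prime $\ll|\Delta|^{1+\ve}$. This exponent is the true one, since $x^2+ny^2$ represents no prime below $n$. Averaging is harder here, because the characters involved belong to different fields. The large sieve inequalities which Rankin--Selberg theory provides for them are efficient only for very long sums.

We will prove a large sieve inequality of the correct strength for these characters. From it we deduce the analogues of both mean value theorems, in ranges which are best possible apart from a power of the logarithm.

\setcounter{section}{2}\setcounter{equation}{0}
\medskip
{\bf 2.} Throughout, $\Delta=\Delta_0f^2$ runs over all negative discriminants, with $\Delta_0$ fundamental. Let $H(\Delta)$ be the class group of the quadratic order of discriminant $\Delta$, let $h=h(\Delta)$ be the class number and $w$ the number of units. We identify $H(\Delta)$ with the group of classes of primitive positive definite forms of discriminant $\Delta$ (see \cite[\S 7]{Cox}). If $F$ is a form in the class $C$, then
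\[
r_C(n)=w^{-1}\#\{\bv\in\Z^2;\ F(\bv)=n\}
\]
is the number of invertible ideals of norm $n$ in $C$. We put $\cL=\log X$ and
\begin{equation}\label{R}
R(X,C)=\frac{h(\Delta)}X\sum_{p\le X}r_C(p)\log p-1,
\end{equation}
\begin{equation}\label{E}
E_1(X,\Delta)=\max_{C\in H(\Delta)}|R(X,C)|,\qquad
E_2(X,\Delta)=\frac1{h(\Delta)}\sum_{C\in H(\Delta)}R(X,C)^2 .
\end{equation}
Let $P(C)$ be the least prime represented by $C$, and let $P(\Delta)=\max_C P(C)$.

The analogue $P(\Delta)\ll|\Delta|^L$ of Linnik's theorem goes back to Fogels \cite{Fog} and Weiss \cite{Wei}; see also Kowalski and Michel \cite{KM}. Thorner and Zaman \cite{TZ} obtained $L=694$. Recently it has been shown that
\begin{equation}\label{QRH}
L_K(s,\chi)\ne0\quad\text{for}\quad\operatorname{Re}s>7/8
\end{equation}
for all Hecke characters of finite order. This is due to OpenAI \cite{Ope} for $K=\mathbb Q$ and $\mathbb Q(\sqrt{-3})$, and to Liu \cite{Liu}, following Cureton and Thorner, for general $K$. By the explicit formula it gives
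\begin{equation}\label{ind}
E_j(X,\Delta)\ll h(\Delta)\bigl(X^{-1/8}\log^2(|\Delta|X)\bigr)^j\qquad(j=1,2),
\end{equation}
and hence $L=4+\ve$.

Our subject is the estimate
\begin{equation}\label{aim}
\sum_{|\Delta|\le Q}E_j(X,\Delta)\ll_{A,\ve}Q\cL^{-A}\quad\text{for}\quad X\ge Q^{\theta_j+\ve}.
\end{equation}
The first results of this type are due to Ditchen \cite{Dit}, who considered fundamental discriminants not divisible by $8$. In a slightly different normalization he obtained $\theta_1=20/3$, $\theta_2=3$. Assuming the Lindel\"of Hypothesis for Rankin--Selberg convolutions he reached $\theta_1=2$, $\theta_2=1$. A direct use of \eqref{ind} gives $\theta_1=4$, $\theta_2=2$, while GRH gives $\theta_1=1$, $\theta_2=1/2$. In the ranges predicted by GRH there are partial results. Zaman \cite{Zam} proved upper bounds of Brun--Titchmarsh type for almost all $\Delta$. Sardari \cite{Sar} showed that a positive proportion of the classes represent a prime $\ll h\log|\Delta|$, provided that enough primes of this size split.

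We will show unconditionally that $\theta_1=1$ and $\theta_2=1/2$ are admissible. The proofs of Theorems \ref{th:1}--\ref{th:3} do not use \eqref{QRH}.

\begin{theorem}\label{th:1}
For every $A>0$ there is a $B=B(A)$ such that for $X\ge3$ and $\cL^B\le Q\le X\cL^{-B}$ we have
\begin{equation}\label{BV}
\sum_{|\Delta|\le Q}\ \max_{C\in H(\Delta)}\biggl|\frac{h(\Delta)}X\sum_{p\le X}r_C(p)\log p-1\biggr|\ll_A\frac Q{(\log X)^A}.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:1}
For every $A>0$ there is a $B'=B'(A)$ such that
\begin{equation}\label{least}
|\Delta|/4\le P(\Delta)\le|\Delta|(\log|\Delta|)^{B'}
\end{equation}
for all but $O_A(Q(\log Q)^{-A})$ negative discriminants with $|\Delta|\le Q$.
\end{corollary}

Thus Linnik's constant for positive definite forms is exactly $1$ for almost all discriminants. The lower bound in \eqref{least} holds for every $\Delta$, so \eqref{BV} is false for $Q=8X$. We make no claim about an individual $\Delta$.

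If we average over the classes too, the range becomes much longer.

\begin{theorem}\label{th:2}
For every $A>0$ there is a $B=B(A)$ such that for $X\ge3$ and $\cL^B\le Q\le X^2\cL^{-B}$ we have
\begin{equation}\label{BDH}
\sum_{|\Delta|\le Q}E_2(X,\Delta)\ll_A Q(\log X)^{-A}.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:2}
For every $A>0$ there is a $B'=B'(A)$ with the following property. For all but $O_A(Q(\log Q)^{-A})$ negative discriminants with $|\Delta|\le Q$, at most $h(\Delta)(\log Q)^{-A}$ classes have $P(C)>|\Delta|^{1/2}(\log|\Delta|)^{B'}$.
\end{corollary}

The exponent $1/2$ is again sharp, because at most $2\pi(X)$ classes represent a prime up to $X$. The range $Q<\cL^B$, omitted in both theorems, is covered by \eqref{ind}.

We turn to the large sieve. For a character $\chi$ of $H(\Delta)$ let
\begin{equation}\label{lam}
\lambda_\chi(n)=\sum_C\chi(C)r_C(n)\quad\text{if }(n,f)=1,\qquad\lambda_\chi(n)=0\quad\text{otherwise}.
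\end{equation}
The principal character is denoted by $\chi_0$. For an odd prime $p$ we define
\begin{equation}\label{W}
W_p(\chi)=\begin{cases}|\chi(\fp)-\chi(\overline\fp)|^2&\text{if }\leg\Delta p=1,\ (p)=\fp\overline\fp,\\0&\text{otherwise}.\end{cases}
\end{equation}

\begin{theorem}\label{th:3}
Let $p$ be an odd prime, $Q\ge3$, $N\ge1$, and let $a_n$ be complex numbers supported on the square-free $n\le N$. Then
\begin{equation}\label{LS}
\sum_{|\Delta|\le Q}\frac1{h(\Delta)}\sum_\chi W_p(\chi)\Bigl|\sum_na_n\lambda_\chi(n)\Bigr|^2\ll p^3(Q+N)\log^8(pQN)\sum_n|a_n|^2 .
\end{equation}
\end{theorem}

Neither $Q$ nor $N$ can be omitted on the right. To see this, take $N=1$, or take $p=3$ and $a_n=\mu^2(n)\lambda_\chi(n)$ with a cubic character of $H(-23)$.

If we do use \eqref{QRH}, we can remove the weight $W_p$ and save a power in the mean value theorems.

\begin{theorem}\label{th:4}
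With $Q$, $N$, $a_n$ as in Theorem \ref{th:3} we have
\begin{equation}\label{LS2}
\sum_{|\Delta|\le Q}\ \sum_{\chi^2\ne\chi_0}\Bigl|\sum_na_n\lambda_\chi(n)\Bigr|^2\ll(Q^{3/2}+Q^{1/2}N)(\log QN)^{O(1)}\sum_n|a_n|^2 .
\end{equation}
Further, for every $\ve>0$ there is a $\delta>0$ such that for $j=1,2$
\begin{equation}\label{power}
\sum_{|\Delta|\le Q}E_j(X,\Delta)\ll_\ve QX^{-\delta}\quad\text{if}\quad X^\ve\le Q\le X^{j-\ve}.
\end{equation}
\end{theorem}

The number of characters in \eqref{LS2} is of order $Q^{3/2}$, so we have square root cancellation on average for all $N\le Q$. For comparison, the inequality of Ditchen \cite[Lemma 3.2]{Dit}, proved by the method of Duke and Kowalski \cite{DK}, has the factor $N+N^{1/2}Q^{5/2+\ve}$, apart from logarithms.

If we open the square in \eqref{LS} without the weight $W_p$, we are led to the equation $x^2+|\Delta|y^2=4mn$. Its solutions produce a main term which can exceed the desired bound by a factor $NQ^{-1/2}$. This term reflects the real characters, on which $W_p$ vanishes. In the count of solutions $W_p$ becomes a periodic function of $y$ with mean zero, and what remains can be estimated by the ordinary large sieve. The removal of an Eisenstein contribution by a local operator is familiar from the trace formula; see, for example, Lindenstrauss and Venkatesh \cite{LV}. For large $N$ we enlarge the discriminant by an auxiliary prime, a device similar to those of Forti and Viola \cite{FV} and Heath-Brown \cite{Hea}. To apply \eqref{LS} we need small primes with $W_p(\chi)\gg1$. A density theorem near $\sigma=1$ supplies these for almost all $\Delta$.

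\setcounter{section}{3}\setcounter{equation}{0}
\medskip
{\bf 3.} In this section we prove Theorem \ref{th:3}. All constants are absolute, $\|a\|^2=\sum|a_n|^2$, and an asterisk restricts a sum to reduced residues. We need two simple lemmas. Let
\[
\nu_q(m,n)=\#\{u\bmod q;\ (u,q)=1,\ mu^2\equiv n\ (\mathrm{mod}\ q)\},
\]
\[
K_d(m,n)=\frac1{\varphi(d)}\sideset{}{^*}\sum_{u\bmod d}\ \sideset{}{^*}\sum_{k\bmod d}e\Bigl(\frac{k(mu^2-n)}d\Bigr).
\]

\begin{lemma}\label{lem:1}
We have
\begin{equation}\label{nu}
\nu_q(m,n)=\sum_{r\mid q}\frac{\mu(r)}r\sum_{d\mid q}K_d(m,n).
\end{equation}
If $\alpha_m$ and $\beta_n$ are supported on $(N,2N]$, then
\begin{equation}\label{K}
\sum_{d\le Y}\Bigl|\sum_{m,n}\alpha_m\beta_nK_d(m,n)\Bigr|\ll(N+Y^2)\|\alpha\|\,\|\beta\| .
\end{equation}
\end{lemma}

\begin{proof}
We detect the congruence by additive characters and reduce the fractions to lowest terms. This gives $\nu_q=(\varphi(q)/q)\sum_{d\mid q}K_d$, which is \eqref{nu}. Put $S_\alpha(t)=\sum\alpha_me(mt)$. For fixed $u$, the number $ku^2$ runs with $k$ over the reduced residues mod $d$. Hence the inner sum in \eqref{K} is in modulus at most
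\[
\Bigl(\sideset{}{^*}\sum_{k\bmod d}|S_\alpha(k/d)|^2\Bigr)^{1/2}\Bigl(\sideset{}{^*}\sum_{k\bmod d}|S_\beta(k/d)|^2\Bigr)^{1/2}.
\]
Now Cauchy's inequality and the additive large sieve \cite[Ch.~7]{IK} give \eqref{K}.
\end{proof}

Let $\Phi(t)=\exp\bigl(-(t-\frac12)^{-1}-(9-t)^{-1}\bigr)$ for $\frac12<t<9$, and $\Phi(t)=0$ otherwise. Then $\Phi\gg1$ on $[1,8]$, and Cauchy's estimate gives the standard bound $\Phi^{(j)}\ll c_1^j\,j!^2$, uniformly in $j\ge0$, with some $c_1\ge1$.

\begin{lemma}\label{lem:2}
Let $z,Z>0$ and $\phi(x)=\Phi((z^2-x^2)/Z)$. For all integers $q\ge1$, $j\ge2$ and $x_0$ we have
\begin{equation}\label{Poisson}
\sum_{x\equiv x_0\,(\mathrm{mod}\ q)}\phi(x)=\frac1q\int_{-\infty}^\infty\phi(x)\,dx+O\biggl(z\Bigl(\frac{c_2j^2zq}Z\Bigr)^j\biggr).
\end{equation}
\end{lemma}

\begin{proof}
We may suppose that $z^2\ge Z/2$, since otherwise $\phi=0$. We have
\[
\phi^{(j)}(x)=\sum_{0\le i\le j/2}\frac{j!}{i!\,(j-2i)!}\,\Phi^{(j-i)}\Bigl(\frac{z^2-x^2}Z\Bigr)\Bigl(\frac{-2x}Z\Bigr)^{j-2i}\Bigl(\frac{-1}Z\Bigr)^i .
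\]
Here $|x|\le z$ on the support, $1/Z\le(2z/Z)^2$, and
\[
\sum_i\frac{(j-i)!^2}{i!\,(j-2i)!}\le j!\sum_i\binom{j-i}i\le2^jj!\,.
\]
Thus $\phi^{(j)}\ll(4c_1j^2z/Z)^j$. The lemma follows from Poisson's formula after $j$ partial integrations.
\end{proof}

For the moment we consider all positive definite integral forms, primitive or not, under the action of $\mathrm{SL}_2(\Z)$. Let $[F]$ be the class of $F$, $\Delta_F$ its discriminant and $w(F)\le6$ the order of its stabilizer. Suppose that
\begin{equation}\label{supp}
a_n=0\quad\text{unless}\quad N<n\le2N,\ \ \mu^2(n)=1,\ \ p\nmid n\qquad(N\ge1/2).
\end{equation}
If $\leg{\Delta_F}p=1$, then the zeros of $F$ in $\mathbb F_p^2$ form two lines. We put $\sigma=1$ on the non-zero vectors of one line, $\sigma=-1$ on those of the other, and
\begin{equation}\label{D}
D(F)=\sum_na_n\sum_{F(\bv)=pn}\sigma(\bv).
\end{equation}
Since $pn$ is square-free, only primitive vectors $\bv$ occur. The value of $|D(F)|$ depends only on $[F]$. If $\leg{\Delta_F}p\ne1$, we put $D(F)=0$. The main step of the proof is the following.

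\begin{prop}
Suppose \eqref{supp}. If $Q\ge c_3$ and $Q\ge p^2N\log^3Q$, then
\begin{equation}\label{V}
\mathcal V(Q):=\sum_{[F]}\Phi\Bigl(\frac{|\Delta_F|}Q\Bigr)\frac{|D(F)|^2}{w(F)}\ll pQ\log^2Q\cdot\|a\|^2 .
\end{equation}
\end{prop}

\begin{proof}
We open the square. A pair $(F,\bv)$ with $\bv\ne0$ has trivial stabilizer. Hence $\mathcal V(Q)$ is the sum of
\[
a_m\overline{a_n}\,\sigma(\bv)\sigma(\bw)\,\Phi(-\Delta_F/Q)
\]
over $m,n$ and over the $\mathrm{SL}_2(\Z)$-orbits of triples $(F,\bv,\bw)$ with $F(\bv)=pm$, $F(\bw)=pn$. As $\bv$ is primitive, we may take
\[
\bv=(1,0),\qquad\bw=(u,y),\qquad F(x_1,x_2)=pmx_1^2+bx_1x_2+cx_2^2 .
\]
The remaining freedom is $(u,b)\mapsto(u+ty,\,b-2pmt)$, $t\in\Z$. We have $\sigma(\bv)\sigma(\bw)=1$ if $p\mid y$, and $\sigma(\bv)\sigma(\bw)=-1$ otherwise. Since $\Delta_F\equiv b^2\pmod p$, the condition $\leg{\Delta_F}p=1$ means simply that $p\nmid b$. The factor $\Phi$ ensures that $F$ is positive definite.

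If $y=0$, then $\bw=\pm\bv$ and $m=n$. There are at most $2pm$ values of $b$, and $O(Q/(pm)+1)$ values of $c$ for each of them. These terms contribute $O(Q\|a\|^2)$.

Let now $y\ne0$. We normalize $0\le u<|y|$ and write $|y|=p^ky'$ with $p\nmid y'$. We have to count the solutions $(u,b,c)$ of
\begin{equation}\label{eq}
pmu^2+buy+cy^2=pn,\qquad p\nmid b .
\end{equation}
Necessarily $(u,y)=1$. An integer $c$ satisfying the equation exists if and only if
\begin{equation}\label{cong}
y\mid p(n-mu^2),\qquad bu\equiv p(n-mu^2)/y\pmod y,
\end{equation}
and then it is unique. For each admissible $u$ this fixes $b$ mod $y$. With $x=2pmu+by$ we have
\begin{equation}\label{disc}
-\Delta_F=(4p^2mn-x^2)/y^2 .
\end{equation}
In particular, only the terms with $|y|\le Y:=6pNQ^{-1/2}$ contribute. By our assumption $Y^2\ll N$. We may suppose that $Y\ge1$.

If $k=0$, there are $\nu_{y'}(m,n)$ admissible $u$. For each of them the condition $p\nmid b$ leaves $p-1$ residue classes mod $py^2$ for $x$.

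If $k\ge1$, then by \eqref{cong} the conditions on $u$, including $p\nmid b$, are
\[
(u,y)=1,\qquad mu^2\equiv n\pmod{y'},\qquad p^{k-1}\,\|\,n-mu^2 .
\]
For each such $u$, the variable $x$ runs through one class mod $y^2$. Put $\eta=\leg{mn}p$, so that $\nu_{p^i}(m,n)=1+\eta$ for $i\ge1$. The last condition is satisfied by $p-2-\eta$ reduced residues mod $p^k$ if $k=1$, and by $(p-1)(1+\eta)$ if $k\ge2$.

Taking the sign into account, the residue classes for $x$ therefore have total density $\kappa_\eta(y)\nu_{y'}(m,n)/y^2$, where
\begin{equation}\label{kappa}
\kappa_\eta(y)=\begin{cases}-(1-1/p)&\text{if }p\nmid y,\\p-2-\eta&\text{if }p\,\|\,y,\\(p-1)(1+\eta)&\text{if }p^2\mid y.\end{cases}
\end{equation}
The decisive fact is that for both values of $\eta$
\begin{equation}\label{zero}
\sum_{y\bmod p^2}\kappa_\eta(y)=-(p-1)^2+(p-1)(p-2-\eta)+(p-1)(1+\eta)=0 .
\end{equation}

We sum over $x$ by Lemma \ref{lem:2}, with $z=2p\sqrt{mn}$, $Z=Qy^2$, $q\le py^2$ and $j=\lceil10\log Q\rceil$. We have $zq/Z\le4p^2N/Q\le4(\log Q)^{-3}$, so each error is $O(Q^{-9})$ if $c_3$ is large. For given $m,n$ the lemma is applied $O(pY^2)=O(Q)$ times. The total error is thus $O(\|a\|^2)$. The integral in \eqref{Poisson} equals $Qy^2z^{-1}\Psi(|y|\sqrt Q/z)$, where
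\[
\Psi(v)=v^{-2}\int_{-1}^1\Phi\bigl((1-s^2)/v^2\bigr)\,ds .
\]
This function is smooth for $v>0$ and vanishes for $v\ge\sqrt2$. For $0<v<1/3$ it equals $\int\Phi(t)(1-tv^2)^{-1/2}dt$, so it extends smoothly to $v=0$. We obtain
\begin{equation}\label{main}
\mathcal V(Q)=\frac Qp\sum_{m,n}\frac{a_m\overline{a_n}}{\sqrt{mn}}\sum_{y\ge1}\kappa_\eta(y)\nu_{y'}(m,n)\Psi(y\xi)+O(Q\|a\|^2),
\end{equation}
where $\xi=\sqrt Q/(2p\sqrt{mn})$. Note that $Y\xi\ge3/2$.

We split the sum into four parts according to the values of $\leg mp$ and $\leg np$, so that $\eta$ is constant in each part. We insert \eqref{nu} with $q=y'$. Then $d,r\le Y$ are prime to $p$, and $y$ runs over the multiples of their least common multiple $[d,r]$. Since $\kappa_\eta([d,r]l)=\kappa_\eta(l)$, it follows from \eqref{kappa} and \eqref{zero} that
\[
T_{d,r}(t):=\sum_{1\le y\le t,\ [d,r]\mid y}\kappa_\eta(y)\ll p^2 .
\]
With $\Psi_1(v)=v\Psi'(v)$, partial summation gives
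\begin{equation}\label{parts}
\sum_{y\ge1,\ [d,r]\mid y}\kappa_\eta(y)\Psi(y\xi)=-\int_1^YT_{d,r}(t)\Psi_1(t\xi)\frac{dt}t .
\end{equation}
Now $\Psi_1(e^s)$ is a Schwartz function of $s$. Hence $\Psi_1(v)=\int\psi(\tau)v^{i\tau}d\tau$ with a fixed integrable $\psi$, and this separates $m$ and $n$ in \eqref{parts}. Each of the four parts of \eqref{main} is therefore
\[
\ll\frac Qp\cdot p^2\int_1^Y\frac{dt}t\ \sum_{r\le Y}\frac1r\ \sup_{\alpha,\beta}\sum_{d\le Y}\Bigl|\sum_{m,n}\alpha_m\beta_nK_d(m,n)\Bigr|,
\]
where the supremum is over the sequences with $|\alpha_n|,|\beta_n|\le|a_n|N^{-1/2}$. By \eqref{K} and $Y^2\ll N$ the supremum is $\ll\|a\|^2$. This proves \eqref{V}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:3}]
Put $\cL_1=\log(pQN)$. Suppose first that \eqref{supp} holds with some $N'\le N$ in place of $N$. If $c_4$ is large, the Proposition applies with
\[
Q_1=c_4p^2(Q+N)\cL_1^3
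\]
in place of $Q$. Let $1\le Q'\le Q$ and $U=(Q_1/Q')^{1/2}\ge p$. Take a form $F$ with $Q'<|\Delta_F|\le2Q'$, $\leg{\Delta_F}p=1$, and a prime $\ell\in(U,2U]$.

For each of the $\ell+1$ sublattices $M\subset\Z^2$ of index $\ell$, let $F_M$ be the restriction of $F$ to $M$, written in an oriented basis. Its discriminant $\ell^2\Delta_F$ lies in $[-8Q_1,-Q_1]$. Every primitive vector belongs to exactly one $M$, and $M/pM=\Z^2/p\Z^2$. With the induced choice of signs we therefore have $D(F)=\sum_MD(F_M)$, whence
\begin{equation}\label{lift}
|D(F)|^2\le(\ell+1)\sum_M|D(F_M)|^2 .
\end{equation}

We count how often a class $[G]$ with $D(G)\ne0$ occurs as $[F_M]$. Since $\ell\mid\Delta_G$, there are $O(\cL_1/\log U)$ choices for $\ell$. Given $\ell$, the form $F$ is equivalent to the extension of $G$ to a lattice $\Z^2+\Z\bv/\ell$ with $\bv\notin\ell\Z^2$ and $\ell^2\mid G(\bv)$. As $G$ represents a square-free number, it is not divisible by $\ell^2$. So one of $G$ and $G/\ell$ is an integral form which is non-zero mod $\ell$, and $\bv$ is a zero of it mod $\ell$. This leaves at most two lattices. Each of them determines $[F]$, and determines $M$ up to an automorphism of $F$. There are thus at most $12$ pairs $([F],M)$.

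Summing \eqref{lift} over $[F]$ and $\ell$ we get
\[
\frac U{\log U}\sum_{Q'<|\Delta_F|\le2Q'}|D(F)|^2\ll\frac{U\cL_1}{\log U}\,\mathcal V(Q_1).
\]
By the Proposition and a dyadic summation over $Q'$,
\begin{equation}\label{geo}
\sum_{[F],\ |\Delta_F|\le Q}|D(F)|^2\ll p^3(Q+N)\cL_1^7\|a\|^2 .
\end{equation}

We now keep only the primitive forms. Let $\leg\Delta p=1$. The forms $\mathrm N(\alpha)/\mathrm N\fb$ on the invertible ideals $\fb$ give each primitive class once as the class of $\fb$ runs over $H(\Delta)$. Let $F$ be this form and $C$ the class of $\fb^{-1}$. The two lines of zeros of $F$ mod $p$ are $\fp\fb/p\fb$ and $\overline\fp\fb/p\fb$. The map $\alpha\mapsto\alpha(\fp\fb)^{-1}$ is $w$-to-one from the non-zero elements of $\fp\fb$ onto the invertible integral ideals of the class $C\overline\fp$, and the image has norm $F(\alpha)/p$. The same holds with $\fp$ and $\overline\fp$ interchanged. With $A_C=\sum_na_nr_C(n)$ this gives
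\[
|D(F)|=w\,|A_{C\overline\fp}-A_{C\fp}| .
\]

If a prime $\ell\mid f$ divides a value of a primitive form, then so does $\ell^2$. To check this we may take the value to be the first coefficient $n$, so that $\Delta=b^2-4nc$, $\ell\mid b$ and $\ell\nmid c$. Then we use $\ell^2\mid\Delta$ for odd $\ell$, and $\Delta/4\equiv0,1\pmod4$ for $\ell=2$. Hence the restriction $(n,f)=1$ in \eqref{lam} is superfluous for square-free $n$, and Parseval's identity gives
\[
\sum_C|A_{C\overline\fp}-A_{C\fp}|^2=\frac1{h(\Delta)}\sum_\chi W_p(\chi)\Bigl|\sum_na_n\lambda_\chi(n)\Bigr|^2 .
\]
Together with \eqref{geo} this proves \eqref{LS} for our special sequences, with $\cL_1^7$ in place of $\cL_1^8$.

In the general case we treat the terms $n=pn'$ separately, using $\lambda_\chi(pn')=\lambda_\chi(p)\lambda_\chi(n')$ and $|\lambda_\chi(p)|\le2$. We then split the sums into $O(\cL_1)$ dyadic parts and apply Cauchy's inequality.
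\end{proof}

\setcounter{section}{4}\setcounter{equation}{0}
\subsubsection*{Proof of Theorems \ref{th:1}, \ref{th:2} and \ref{th:4}}

{\bf 4.} We will use the following classical facts; see \cite[\S\S 3, 7, 9]{Cox} and \cite[\S 4.8]{Miy}. We have $h(\Delta)\ll|\Delta|^{1/2}\log|\Delta|$ and
\begin{equation}\label{Euler}
\sum_{n=1}^\infty\frac{\lambda_\chi(n)}{n^s}=\prod_\ell\Bigl(1-\lambda_\chi(\ell)\ell^{-s}+\leg\Delta\ell\ell^{-2s}\Bigr)^{-1},\qquad|\lambda_\chi(\ell)|\le2 .
\end{equation}
If $\chi$ is real, then
\begin{equation}\label{genus}
\lambda_\chi(p)=\leg{d_1}p+\leg{d_2}p\qquad(p\nmid\Delta).
\end{equation}
Here $(d_1,d_2)=(1,\Delta_0)$ for $\chi=\chi_0$; otherwise $d_1,d_2$ are fundamental discriminants, different from $1$, which divide $\Delta$. There are at most $2^{\omega(\Delta)}$ real characters, hence at most $4^{\omega(\Delta)}$ characters with $\chi^4=\chi_0$. If $\chi$ is not real, then the $\lambda_\chi(p)$, $p\nmid\Delta$, are the Hecke eigenvalues of a cuspidal newform of weight one. Its level $q$ satisfies $\Delta_0\mid q\mid\Delta$, its nebentypus is induced by $\leg{\Delta_0}\cdot$, and its $L$-function is a Hecke $L$-function of $\mathbb Q(\sqrt\Delta)$.

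Let $\mathcal F$ consist of all these newforms and of the non-principal primitive real Dirichlet characters. For $\pi\in\mathcal F$ let $q_\pi$ be the conductor, $\lambda_\pi(n)$ the coefficients of $L(s,\pi)$, and $N(\alpha,T,\pi)$ the number of its zeros $\varrho=\beta+i\gamma$ with $\beta\ge\alpha$, $|\gamma|\le T$. We need the density theorem
\begin{equation}\label{dens}
\sum_{\pi\in\mathcal F,\ q_\pi\le Y}N(\alpha,T,\pi)\ll(YT)^{c_5(1-\alpha)}\qquad(9/10\le\alpha\le1;\ \ Y,T\ge3).
\end{equation}
For Dirichlet characters this goes back to Gallagher \cite{Gal}, and it is contained in \cite[Corollary 1]{Pin}. For the newforms it is a special case of Brumley, Thorner and Zaman \cite[Theorem 1.2]{BTZ}, which extends \cite{KM}. We also need the explicit formula \cite[\S 5.6]{IK}: for $y\ge T\ge2$,
\begin{equation}\label{expl}
\sum_{p\le y}\lambda_\pi(p)\log p=-\sum_{|\gamma|\le T}\frac{y^\varrho-1}\varrho+O\Bigl(\bigl(\tfrac yT+y^{1/2}\bigr)\log^2(q_\pi y)\Bigr).
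\end{equation}

Put $\delta_0=\min\bigl(1/10,1/(8c_5)\bigr)$. We call $\pi$ \emph{irregular} if $N(1-\delta_0,q_\pi,\pi)>0$. By \eqref{dens} there are $O(Y^{1/4})$ irregular $\pi$ with $q_\pi\le Y$. For all other $\pi$, \eqref{expl} with $T=\min(q_\pi,y)$ gives
\begin{equation}\label{reg}
\sum_{p\le y}\lambda_\pi(p)\log p\ll\bigl(y^{1-\delta_0}+y/q_\pi\bigr)\log^2(q_\pi y)\qquad(y\ge2).
\end{equation}

Let $X$ be large, and let $V$ be a parameter with
\begin{equation}\label{par}
\cL^3\le V\le X^{\delta_0},\qquad V^8\le Q\le X^2 .
\end{equation}
Until $V$ is chosen, all implied constants are absolute, including those in the exponents $\cL^{O(1)}$. Let $S$ be the largest of the numbers
\[
\Bigl|\frac1X\sum_{p\le X}\log p-1\Bigr|,\qquad\Bigl|\frac1X\sum_{p\le X}\leg dp\log p\Bigr|\quad(d\text{ fundamental},\ 1<|d|\le V).
\]
Clearly $S\ll1$. We will show that for $j=1,2$
\begin{equation}\label{goal}
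\sum_{|\Delta|\le Q}E_j(X,\Delta)\ll Q\cL^{O(1)}\bigl(V^{-1/2}+S\bigr)\quad\text{if}\quad Q\le X^jV^{-8}.
\end{equation}

Put $\vartheta(\chi)=\sum_{p\le X}\lambda_\chi(p)\log p$ for $\chi\ne\chi_0$, and let $\vartheta(\chi_0)$ be the corresponding sum minus $X$. Then $XR(X,C)=\sum_\chi\overline\chi(C)\vartheta(\chi)$, so
\begin{equation}\label{orth}
E_1(X,\Delta)\le\frac1X\sum_\chi|\vartheta(\chi)|,\qquad E_2(X,\Delta)=\frac1{X^2}\sum_\chi|\vartheta(\chi)|^2 .
\end{equation}

We record an elementary count (cf.\ \cite[Lemma 3.1]{BG}). If $F$ is a reduced form with coefficients $a,b,c$, so that $a$ is its minimum and $ac\asymp|\Delta_F|$, then for every $Z>0$
\begin{equation}\label{count}
\#\{\bv\ne0;\ F(\bv)\le Z\}=2\pi Z|\Delta_F|^{-1/2}+O\bigl((Z/a)^{1/2}\bigr).
\end{equation}
For $Z<a$ this is trivial. Otherwise we count along the $O(1+\sqrt{Z/c})$ horizontal lattice lines which meet the ellipse, each in a segment of length $O(\sqrt{Z/a})$.

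If $X<c$, then the only primitive vectors with $F(\bv)\le X$ are among $\pm(1,0)$. If $X\ge c$, then $\sqrt{X/a}\ll X|\Delta_F|^{-1/2}$. Hence $\sum_{p\le X}r_C(p)\ll X|\Delta|^{-1/2}+1$, and
\begin{equation}\label{triv}
R(X,C)\ll\cL^2\qquad(|\Delta|\le X^2).
\end{equation}

A discriminant with $|\Delta|\le Q$ will be called \emph{exceptional} if at least one of the following holds:

(a) $|\Delta|\le Q/V$ or $f>V$;

(b) $\Delta$ is divisible by a fundamental discriminant $d$ such that $|d|>V$ and $\leg d\cdot$ is irregular;

(c) the newform of some non-real character of $H(\Delta)$ is irregular.

\begin{lemma}\label{lem:3}
There are $O(QV^{-1/2})$ exceptional discriminants. If $|\Delta|\le Q$ and $\Delta$ is not exceptional, then with $P_0=\cL^{3/\delta_0}$ we have
\begin{alignat}{2}
\vartheta(\chi)&\ll X(\cL^2V^{-1}+S)&\qquad&\text{if }\chi^4=\chi_0,\label{four}\\
\sum_{2<p\le P_0}W_p(\chi)\log p&\ge P_0/2&&\text{if }\chi^4\ne\chi_0.\label{small}
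\end{alignat}
\end{lemma}

\begin{proof}
Case (a) occurs $O(Q/V)$ times. Case (b) occurs at most $\sum Q/|d|\ll QV^{-3/4}$ times, where the sum is over the irregular $d$ with $|d|>V$. A newform determines $\Delta_0$ through its nebentypus. So (c) adds $O(VQ^{1/4})$ discriminants with $f\le V$, which is admissible by \eqref{par}.

If $\Delta$ is not exceptional, then $|\Delta_0|\ge QV^{-3}>V$. Thus \eqref{reg} applies, with $q_\pi>V$, to the newforms of all non-real characters of $H(\Delta)$. It also applies to $\leg d\cdot$ for all fundamental $d\mid\Delta$ with $|d|>V$, including $d=\Delta_0$. The primes dividing $2\Delta$ contribute $O(\cL)$ to our sums. Now \eqref{four} follows from \eqref{genus}, \eqref{reg} and the definition of $S$.

For $p\nmid2\Delta$ we have
\begin{equation}\label{Wid}
W_p(\chi)=1+\leg{\Delta_0}p-\lambda_{\chi^2}(p).
\end{equation}
If $\chi^4\ne\chi_0$, then $\chi^2$ is not real. By \eqref{reg} and the prime number theorem, the sum in \eqref{small} is $(1+o(1))P_0+O(P_0/\cL)$.
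\end{proof}

By \eqref{triv}, the exceptional discriminants give an admissible contribution to \eqref{goal}. The same is true of the characters with $\chi^4=\chi_0$ in \eqref{orth}, by \eqref{four} and $\sum_{n\le Q}4^{\omega(n)}\ll Q\cL^3$. It remains to treat the set $\mathcal G$ of pairs $(\Delta,\chi)$ with $|\Delta|\le Q$, $\Delta$ not exceptional and $\chi^4\ne\chi_0$.

For a function $s$ on $\mathcal G$ let
\[
\|s\|_{\mathcal G}^2=\sum_{(\Delta,\chi)\in\mathcal G}\frac{|s(\chi)|^2}{h(\Delta)} .
\]
Then
\begin{equation}\label{CS}
\|1\|_{\mathcal G}\le Q^{1/2},\qquad\sum_{\mathcal G}|s_1(\chi)s_2(\chi)|\ll Q^{1/2}\cL\,\|s_1\|_{\mathcal G}\|s_2\|_{\mathcal G}.
\end{equation}
We multiply \eqref{LS} by $\log p$, sum over $2<p\le P_0$ and use \eqref{small}. For $a_n$ supported on the square-free $n\le N\le2X$ this gives
\begin{equation}\label{LSG}
\Bigl\|\sum_na_n\lambda_\chi(n)\Bigr\|_{\mathcal G}^2\ll(Q+N)\cL^{O(1)}\sum_n|a_n|^2 .
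\end{equation}
In particular,
\[
\frac1{X^2}\sum_{\mathcal G}|\vartheta(\chi)|^2\ll Q\cL^{O(1)}\bigl(Q^{1/2}X^{-1}+Q^{-1/2}\bigr),
\]
which proves \eqref{goal} for $j=2$.

For $j=1$ we use Vaughan's method \cite{Vau}. Let $g_\chi$ be the completely multiplicative function with $g_\chi(2)=g_\chi(3)=0$ and $g_\chi(\ell)=\lambda_\chi(\ell)$ for primes $\ell\ge5$. Then $|g_\chi(n)|\le\min(2^{\Omega(n)},n^{1/2})$.

\begin{lemma}\label{lem:4}
If $1\le N\le2X$ and $|a_n|\le\tau(n)$, then
\begin{equation}\label{II}
\Bigl\|\sum_{n\le N}a_ng_\chi(n)\Bigr\|_{\mathcal G}\ll\bigl((Q+N)N\bigr)^{1/2}\cL^{O(1)}.
\end{equation}
\end{lemma}

\begin{proof}
Only the $n$ prime to $6$ contribute. We write $n=n_1k^2$ with $n_1$ square-free, so that $g_\chi(n)=\lambda_\chi(n_1)g_\chi(k)^2$. We have $\sum_{n_1\le N/k^2}|a_{n_1k^2}|^2\ll\tau(k^2)^2Nk^{-2}\cL^3$. By the triangle inequality and \eqref{LSG}, the left side of \eqref{II} is
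\[
\ll\bigl((Q+N)N\bigr)^{1/2}\cL^{O(1)}\sum_{k\le X,\ (k,6)=1}\frac{4^{\Omega(k)}\tau(k^2)}k .
\]
The last sum is at most $\prod_{5\le\ell\le X}\sum_{i\ge0}(2i+1)(4/\ell)^i\ll\cL^{12}$.
\end{proof}

\begin{lemma}\label{lem:5}
For $1\le Z\le X$ we have
\begin{equation}\label{I}
\Bigl\|\sum_{n\le Z}g_\chi(n)\Bigr\|_{\mathcal G}\ll V(QZ)^{1/2}\cL^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $F$ be a form in the class $C$ and $a(C)$ its minimum. Modulo a prime $\ell\mid f$, the form $F$ is a non-zero multiple of the square of a linear form. So for square-free $r\mid f$ the vectors with $r\mid F(\bv)$ form a sublattice of index $r$, on which the minimum of $F$ is at least $a(C)$. From \eqref{count} and M\"obius inversion we get
\[
\sum_{n\le Z,\ (n,f)=1}r_C(n)=\frac{2\pi\varphi(f)Z}{wf|\Delta|^{1/2}}+O\biggl(f\Bigl(\frac Z{a(C)}\Bigr)^{1/2}\biggr).
\]
The main term does not depend on $C$, and on $\mathcal G$ we have $\chi\ne\chi_0$ and $f\le V$. There are $O(Q)$ reduced forms with a given first coefficient $a$ and $|\Delta|\le Q$, since $|b|\le a$ and $3ac\le Q$. By Parseval's identity,
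\begin{equation}\label{Ilam}
\Bigl\|\sum_{n\le Z}\lambda_\chi(n)\Bigr\|_{\mathcal G}^2\ll V^2Z\sum_{|\Delta|\le Q}\sum_C\frac1{a(C)}\ll V^2ZQ\cL .
\end{equation}

By \eqref{Euler} we have $g_\chi=u_\chi*\lambda_\chi$, where $u_\chi$ is multiplicative and
\[
\sum_{i\ge0}u_\chi(\ell^i)z^i=\begin{cases}1-\lambda_\chi(\ell)z+\leg\Delta\ell z^2&\text{if }\ell\le3,\\[2pt]1+\leg\Delta\ell z^2\bigl(1-\lambda_\chi(\ell)z\bigr)^{-1}&\text{if }\ell\ge5.\end{cases}
\]
Hence $|u_\chi|$ has a multiplicative majorant $u$, independent of $\Delta$ and $\chi$, with
\[
\sum_{k\le X}\frac{u(k)}{k^{1/2}}\ll\prod_{5\le\ell\le X}\Bigl(1+\frac1{\ell(1-2\ell^{-1/2})}\Bigr)\ll\cL .
\]
Now \eqref{I} follows from the triangle inequality and \eqref{Ilam}, applied with $Z/k$ in place of $Z$.
\end{proof}

Suppose now that $Q\le XV^{-8}$. By convexity $2^iX^{1/i}\ll X^{1/2}$ for $2\le i\le\cL/\log5$. Estimating the higher prime powers in this way, we have on $\mathcal G$
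\[
\vartheta(\chi)=\sum_{n\le X}\Lambda(n)g_\chi(n)+O(X^{1/2}\cL).
\]
The terms with $n\le V$ contribute $O(V^{3/2})=O(X^{1/2})$. Vaughan's identity gives
\begin{equation}\label{Vau}
\vartheta(\chi)=\Sigma_1-\Sigma_2+\Sigma_3+O(X^{1/2}\cL),
\end{equation}
where
\begin{align*}
\Sigma_1&=\sum_{m\le V}\mu(m)g_\chi(m)\sum_{n\le X/m}g_\chi(n)\log n,\\
\Sigma_2&=\sum_{k,\,m\le V}\Lambda(k)\mu(m)g_\chi(km)\sum_{n\le X/(km)}g_\chi(n),\\
\Sigma_3&=\sum_{\substack{m,\,n>V\\mn\le X}}\Lambda(m)b_n\,g_\chi(m)g_\chi(n),\qquad b_n=\sum_{d\mid n,\ d>V}\mu(d).
\end{align*}
By Lemma \ref{lem:5}, partial summation and $|g_\chi(m)|\le m^{1/2}$, the sums $\Sigma_1$ and $\Sigma_2$ have norm $\ll V^3(QX)^{1/2}\cL^3$. The same bound holds for the error term in \eqref{Vau}. By \eqref{CS} their contribution to $\sum_{\mathcal G}|\vartheta(\chi)|$ is
\begin{equation}\label{T1}
\ll Q^{3/2}X^{1/2}V^3\cL^4\le QXV^{-1}\cL^4 .
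\end{equation}

We split $\Sigma_3$ into $O(\cL^2)$ parts with $M<m\le2M$, $N<n\le2N$, where $M,N\ge V$ and $MN\le X$. We remove the condition $mn\le X$ by Perron's formula at the point $[X]+1/2$, integrating over $\operatorname{Re}s=1/\cL$, $|\operatorname{Im}s|\le X^3$. The error is $O(X^{-2})$ for each pair $m,n$, hence $O(1)$ for each character, and this is covered by \eqref{T1}. The integral of $1/|s|$ is $O(\cL)$. By \eqref{CS} and Lemma \ref{lem:4}, each part contributes
\begin{equation}\label{T2}
\begin{aligned}
&\ll Q^{1/2}\bigl((Q+M)(Q+N)MN\bigr)^{1/2}\cL^{O(1)}\\
&\ll QX\bigl((Q/X)^{1/2}+V^{-1/2}+Q^{-1/2}\bigr)\cL^{O(1)}\ll QXV^{-1/2}\cL^{O(1)},
\end{aligned}
\end{equation}
where we used $M,N\le X/V$. The estimates \eqref{T1} and \eqref{T2} prove \eqref{goal} for $j=1$.

\begin{proof}[Proof of Theorems \ref{th:1} and \ref{th:2}]
We choose $V=\cL^{B/8}$, with $B$ large in terms of $A$, and we may suppose that $X$ is large in terms of $B$. Then \eqref{par} and $Q\le X^jV^{-8}$ hold in the stated ranges. The Siegel--Walfisz theorem gives $S\ll_BV^{-1}$. So \eqref{BV} and \eqref{BDH} follow from \eqref{goal}.
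\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:1} and \ref{cor:2}]
The values of the principal form are squares on the first axis and at least $|\Delta|/4$ off it. This gives the lower bound in \eqref{least}. For the upper bounds we may suppose that $Q$ is large and $|\Delta|>Q(\log Q)^{-A}$.

If $P(C)>X$, then $R(X,C)=-1$. Hence Corollary \ref{cor:1} follows from Theorem \ref{th:1} with $X=Q(\log Q)^{B(A)+1}$. Similarly, the proportion of the classes with $P(C)>X$ is at most $E_2(X,\Delta)$. Corollary \ref{cor:2} therefore follows from Theorem \ref{th:2}, with $2A$ in place of $A$ and $X=Q^{1/2}(\log Q)^{B(2A)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:4}]
This is the only proof in which we use \eqref{QRH}. Together with \eqref{expl} for $T=y$ it gives
\begin{equation}\label{half}
\sum_{p\le y}\lambda_\pi(p)\log p\ll y^{7/8}\log^2(q_\pi y)
\end{equation}
for every $\pi\in\mathcal F$, and the corresponding error term in the prime number theorem.

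By \eqref{genus}, \eqref{Wid} and \eqref{half}, the inequality \eqref{small} now holds for all $|\Delta|\le Q$ and all $\chi$ with $\chi^2\ne\chi_0$, if we take $P_0=(c_6\log Q)^{17}$ with $c_6$ large. We sum \eqref{LS} over $p$ as before and use $h(\Delta)\ll Q^{1/2}\log Q$. This gives \eqref{LS2}.

Finally, we have $S\ll X^{-1/8}\cL^2$. So \eqref{power} follows from \eqref{goal} with $V=X^{\min(\delta_0,\,\ve/8)}$.
\end{proof}

\begin{thebibliography}{BTZ}
\small

\bibitem[BG]{BG} V. Blomer and A. Granville, Estimates for representation numbers of quadratic forms, \emph{Duke Math. J.} {\bf 135} (2006), 261--302.

\bibitem[Bom]{Bom} E. Bombieri, On the large sieve, \emph{Mathematika} {\bf 12} (1965), 201--225.

\bibitem[BTZ]{BTZ} F. Brumley, J. Thorner and A. Zaman, Zeros of Rankin--Selberg $L$-functions at the edge of the critical strip, \emph{J. Eur. Math. Soc.} {\bf 24} (2022), 1471--1541; arXiv:1804.06402.

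\bibitem[Cox]{Cox} D. A. Cox, \emph{Primes of the Form $x^2+ny^2$}, Wiley, 1989.

\bibitem[Dit]{Dit} J. J. Ditchen, On the average distribution of primes represented by binary quadratic forms, arXiv:1312.1502.

\bibitem[DK]{DK} W. Duke and E. Kowalski, A problem of Linnik for elliptic curves and mean-value estimates for automorphic representations, \emph{Invent. Math.} {\bf 139} (2000), 1--39.

\bibitem[Fog]{Fog} E. Fogels, On the distribution of prime ideals, \emph{Acta Arith.} {\bf 7} (1962), 255--269.

\bibitem[FV]{FV} M. Forti and C. Viola, On the large sieve type estimates for the Dirichlet series operator, \emph{Proc. Sympos. Pure Math.} {\bf 24} (1973), 31--49.

\bibitem[Gal]{Gal} P. X. Gallagher, A large sieve density estimate near $\sigma=1$, \emph{Invent. Math.} {\bf 11} (1970), 329--339.

\bibitem[Hea]{Hea} D. R. Heath-Brown, A mean value estimate for real character sums, \emph{Acta Arith.} {\bf 72} (1995), 235--275.

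\bibitem[IK]{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc., 2004.

\bibitem[KM]{KM} E. Kowalski and P. Michel, Zeros of families of automorphic $L$-functions close to 1, \emph{Pacific J. Math.} {\bf 207} (2002), 411--431.

\bibitem[LV]{LV} E. Lindenstrauss and A. Venkatesh, Existence and Weyl's law for spherical cusp forms, \emph{Geom. Funct. Anal.} {\bf 17} (2007), 220--251.

\bibitem[Liu]{Liu} B. Liu, Zero-free half-planes for Hecke $L$-functions over number fields and Quasi-Riemann Hypothesis, preprint, 2026, arXiv:2610.26835.

\bibitem[Miy]{Miy} T. Miyake, \emph{Modular Forms}, Springer, 1989.

\bibitem[Ope]{Ope} OpenAI, The Quasi-Riemann Hypothesis: a zero-free half-plane $\operatorname{Re}s>7/8$, preprint, 2026, github.com/openai/math.

\bibitem[Pin]{Pin} J. Pintz, Some new density theorems for Dirichlet $L$-functions, arXiv preprint, 2018.

\bibitem[Sar]{Sar} N. T. Sardari, The least prime number represented by a binary quadratic form, \emph{J. Eur. Math. Soc.} {\bf 23} (2021), 1161--1223.

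\bibitem[TZ]{TZ} J. Thorner and A. Zaman, An explicit bound for the least prime ideal in the Chebotarev density theorem, \emph{Algebra Number Theory} {\bf 11} (2017), 1135--1197.

\bibitem[Vau]{Vau} R. C. Vaughan, An elementary method in prime number theory, \emph{Acta Arith.} {\bf 37} (1980), 111--115.

\bibitem[Vin]{Vin} A. I. Vinogradov, The density hypothesis for Dirichlet $L$-series, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} {\bf 29} (1965), 903--934.

\bibitem[Wei]{Wei} A. Weiss, The least prime ideal, \emph{J. Reine Angew. Math.} {\bf 338} (1983), 56--94.

\bibitem[Zam]{Zam} A. Zaman, Primes represented by positive definite binary quadratic forms, \emph{Q. J. Math.} {\bf 69} (2018), 1353--1386.

\end{thebibliography}

\end{document}
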